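\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\om}{\omega}
\newcommand{\vp}{\varphi}
\newcommand{\eps}{\varepsilon}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\BB}{\mathscr{B}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\DeclareMathOperator{\MA}{MA}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Aut}{Aut}

\begin{document}
\title[One embedding decides properness]{Stable Pairs and the Mabuchi Functional: One Embedding Decides Properness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Mabuchi energy of a polarized manifold is proper if and only if one of Paul's pairs, attached to a single projective embedding, is semistable. The embedding and the margin of stability depend only on the Hilbert polynomial. It follows that the existence of a cscK metric with finite automorphism group is a Zariski open condition. The margin cannot be omitted: we construct a K-stable sevenfold with finite automorphism group which is stable in every large embedding and has no cscK metric.
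\end{abstract}
\maketitle

\section{Statement of Main Results}

Let $(X,L)$ be a polarized manifold of dimension $n$, and let $\om$ be the curvature of a positive metric $h$ on $L$. Write $\HH$ for the space of K\"ahler potentials, $\nu$ for the Mabuchi energy and $J$ for Aubin's functional. One calls $\nu$ \emph{proper} if $\nu-tJ$ is bounded below on $\HH$ for some $t>0$.

Embed $X$ in $\PP^N$ by $|kL|$ and put $G=SL(N+1,\CC)$. A pair $(v,w)$ of nonzero vectors in two $G$-modules is \emph{semistable} if the projective orbits $G\cdot[(v,w)]$ and $G\cdot[(v,0)]$ have disjoint closures. Let $R$ and $\Delta$ be the resultant and the hyperdiscriminant of $X\subset\PP^N$, and let $\mathbf I$ be the identity matrix. For an integer $m\geq1$ consider the pair
\begin{equation}
\mathsf P_{k,m}:=\big(\mathbf I^{\deg R\deg\Delta}\otimes R^{(km-1)\deg\Delta},\ \Delta^{km\deg R}\big).
\end{equation}
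The embedded variety is \emph{stable} if $\mathsf P_{k,m}$ is semistable for some $m$. We think of $1/m$ as the margin of stability.

Paul \cite{P21} proved that $\nu$ is proper exactly when $(X,L)$ is \emph{asymptotically stable}. This means that, for some $m$ and $C$ and for \emph{all} large $k$, the two orbit closures of $\mathsf P_{k,m}$ are at Mahler distance at least $\exp(-Ck^{2n+1})$. We show that the distance can be ignored and that one value of $k$ is enough.

\begin{theorem}\label{main}
Fix a polynomial $P$ of degree $n$. There are constants $A$ and $m_0$, depending only on $P$, with the following property. Choose any integers $m\geq m_0$ and $k\geq Am^{4^{n+2}}$. Then for every polarized manifold with Hilbert polynomial $P$,
\[
\nu\text{ is proper on }\HH\quad\Longleftrightarrow\quad\mathsf P_{k,m}\text{ is semistable}.
\]
The implication from right to left holds for all $m\geq 1$.
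\end{theorem}

By Chen--Cheng \cite{CC} and Berman--Darvas--Lu \cite{BDL20}, $\nu$ is proper if and only if $\Aut(X,L)$ is finite and $c_1(L)$ contains a cscK metric. So this property is decided by one finite dimensional orbit problem. The proof also gives the following.

\begin{corollary}\label{open}
In a smooth projective family of polarized manifolds over a complex variety, the fibres which have finite automorphism group and carry a cscK metric form a Zariski open set.
\end{corollary}

Both results come from a quantitative statement. Let $\BB_k\subset\HH$ be the space of Bergman potentials $\frac1k\log\sum|s_i|^2_{h^k}$, where $(s_i)$ runs over the bases of $H^0(X,kL)$. Define
\[
\gamma:=\sup\{t:\inf_{\HH}(\nu-tJ)>-\infty\},\qquad
\gamma_k:=\sup\{t:\inf_{\BB_k}(\nu-tJ)>-\infty\}.
\]
These numbers do not depend on $h$. Properness means $\gamma>0$, and stability of the $k$th embedding means $\gamma_k>0$ (Lemma \ref{pairs}).

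\begin{theorem}\label{rate}
There is a constant $A$, depending only on the Hilbert polynomial, such that for all $k\geq A$
\[
\gamma\leq\gamma_k\leq\gamma+Ak^{-a},\qquad a:=4^{-(n+2)}.
\]
\end{theorem}

One might hope to replace the margin in Theorem \ref{main} by plain stability, at least after allowing all large $k$. This is impossible.

\begin{theorem}\label{example}
There is a polarized manifold $(X,L)$ of dimension $7$, with finite automorphism group, such that $\gamma_k>0$ for all large $k$ and $\gamma=0$. It is K-stable, and $c_1(L)$ contains no cscK metric.
\end{theorem}

\subsection{Discussion}
Dervan and Reboulet \cite{DR} characterized coercivity on the spaces $\BB_k$ by stability with respect to arcs. Following Li \cite{Li}, Boucksom--Jonsson \cite{BJ} and Darvas--Zhang \cite{DZ}, Trusiani \cite{Tru} proved the uniform Yau--Tian--Donaldson conjecture. Together these works show that a margin common to infinitely many embeddings implies properness, but they give no bound on the embeddings needed. Dervan \cite{Der} deduced that the locus in Corollary \ref{open} is a countable intersection of Zariski open sets. Its openness, conjectured by Donaldson, was known for K\"ahler--Einstein Fano manifolds \cite{Don,Oda} and for certain surfaces \cite{ZZ}.

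Our main tool is Theorem \ref{approx}, a version of Tian's density theorem \cite{Tian} in which the level $k$ does not depend on the metric being approximated. Its proof does not use the non-Archimedean results just quoted, but it borrows several ideas. Lemma \ref{demailly} is Demailly's approximation, as used in \cite{BBJ}. Proposition \ref{entropy} is modelled on the discrepancy estimate of Trusiani and Boucksom \cite{Tru}. Equation \eqref{AY} is the regularization of \cite{Ber,DZ}. Lemma \ref{cells} is a crude relative of the complex cells of \cite{BN}.

Liu \cite{Liu}, building on \cite{ACGT}, gave a K-polystable manifold with no cscK metric and with $\Aut^0=\CC^*$, and asked about finite groups. Tian and Zhang \cite{TZ} described the cusp limits of that example. They also report, without presenting it, an unverified candidate with finite group which is a finite quotient of a projective bundle. Our example has this shape too. What is new is the proof of stability, which treats all arcs at once.

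We do not claim that the exponent $a$ is optimal, and the constant $m_0$ is not effective. The semistable half of Paul's theorem has no improvement like Theorem \ref{main}. Indeed, by Theorem \ref{rate} and Lemma \ref{pairs}, $\nu$ is bounded below on each large $\BB_k$ exactly when $\gamma\geq0$, and \cite{TZ} contains a surface with $\gamma\geq0$ and $\inf_\HH\nu=-\infty$.

Section 2 collects energy estimates and relates $\gamma_k$ to pairs. Sections 3 and 4 prove the approximation theorem. Section 5 proves Theorems \ref{main} and \ref{rate} and Corollary \ref{open}. Section 6 contains the example.

\section{Energy Functionals and Stable Pairs}

Put $V=L^n$, $dd^c=\frac{i}{2\pi}\partial\bar\partial$, $\om_\vp=\om+dd^c\vp$ and $\MA(\vp)=\om_\vp^n/V$. Let $\bar S$ be the mean scalar curvature. Fix $r\geq2$ such that $jL$ is very ample for $j\geq r$ and both $rL\pm K_X$ are ample. By Matsusaka's boundedness theorem \cite{Mat}, $r$ can be chosen in terms of the Hilbert polynomial.

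\emph{The letter $A$ denotes constants depending only on $n,V,r$. The letter $C$ denotes constants that may depend on $(X,L,h)$ and on the levels of the Bergman spaces involved, but not on the potentials.}

Take K\"ahler forms $\theta_\pm\in c_1(rL\pm K_X)$, and choose $h$ with $\om=(\theta_++\theta_-)/2r$. Then $\theta:=(\theta_+-\theta_-)/2\in c_1(K_X)$ satisfies $-r\om<\theta<r\om$, and so $|\bar S|\leq nr$. Let $dV$ be the smooth probability volume form with $\Ric(dV)=-\theta$. Set
\[
\Ent(\mu|\mu')=\int\log\frac{\mu}{\mu'}\,d\mu,\qquad H(\vp)=\Ent(\MA(\vp)|dV)\geq0,
\]
\[
I(\vp,\psi)=\int(\vp-\psi)(\MA(\psi)-\MA(\vp)),\qquad I(\vp)=I(\vp,0).
\]
Let $E$ be the primitive of $\MA$ with $E(0)=0$. Then $J(\vp)=\int\vp\MA(0)-E(\vp)$ and $\frac1{n+1}I\leq J\leq I$. The Chen--Tian formula says that
\begin{equation}\label{CT}
d(\nu-H)_\vp(f)=\frac1V\int f\,\big(n\theta\wedge\om_\vp^{n-1}+\bar S\om_\vp^n\big).
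\end{equation}
For a probability measure $\mu$, Jensen's inequality gives
\begin{equation}\label{gibbs}
\int g\,d\mu\leq\Ent(\mu|\mu')+\log\int e^g\,d\mu'.
\end{equation}

Lelong numbers of $\om$-psh functions are at most $r^{n-1}V$, because $rL$ is very ample. Put $\alpha=1/(2r^{n-1}V)$. The uniform Skoda theorem \cite{Zer} gives
\begin{equation}\label{skoda}
\int e^{\alpha(\sup w-w)}dV\leq C\qquad\text{for all $\om$-psh functions }w.
\end{equation}
With \eqref{gibbs} this yields
\begin{equation}\label{IH}
I(\vp)\leq\int(\sup\vp-\vp)\MA(\vp)\leq AH(\vp)+C.
\end{equation}

Let $\kappa=2^{-n}$. We quote from \cite[Theorem 1.8, Lemma 1.9]{BBEGZ} the quasi-triangle inequality $I(\vp,\psi)\leq A(I(\vp,w)+I(w,\psi))$ and the estimate
\begin{equation}\label{grad}
\int d(\vp-\psi)\wedge d^c(\vp-\psi)\wedge\om_w^{n-1}\leq AI(\vp,\psi)^{2\kappa}\big(I(\vp,w)+I(\psi,w)\big)^{1-2\kappa}.
\end{equation}

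\begin{lemma}
Let $\vp,\psi,w_1,w_2\in\HH$, and let $K$ be the largest value of $I$ on two of these four potentials. Then
\begin{equation}\label{CS}
\Big|\int(w_1-w_2)(\MA(\vp)-\MA(\psi))\Big|\leq A\sqrt{I(\vp,\psi)\,K}.
\end{equation}
If $\mathcal E$ is either $J$ or $\nu-H$, then
\begin{equation}\label{holder}
|\mathcal E(\vp)-\mathcal E(\psi)|\leq AI(\vp,\psi)^\kappa\big(I(\vp)+I(\psi)\big)^{1-\kappa}+C.
\end{equation}
In particular $|\nu-H|\leq AJ+C$.
\end{lemma}

\begin{proof}
The function $I(\vp,\cdot)$ is comparable to Aubin's functional based at $\vp$, which is convex. So the values of $I$ on the convex hull of the four potentials are at most $AK$. A product of $n-1$ of their K\"ahler forms is at most $A\om_w^{n-1}$, where $w$ is their barycentre. Now \eqref{CS} follows from an integration by parts, the Cauchy--Schwarz inequality and \eqref{grad}.

For \eqref{holder}, differentiate along $\vp_t=\psi+tf$ with $f=\vp-\psi$. In \eqref{CT}, replace $\om_{\vp_t}$ by $\om$. The resulting integral is $O(1)$, since it pairs $f$ with a fixed smooth form of total mass zero. The error is a sum of terms $\int df\wedge d^c\vp_t\wedge\Omega$, with coefficients bounded by $A$. Here $\Omega$ is a product of the forms $\om$, $\om_{\vp_t}$ and $r\om+\theta\leq2r\om$. Apply Cauchy--Schwarz and \eqref{grad} again. The same argument applies to $J$.
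\end{proof}

Fix $k\geq r$ and a basis $(S_i)$ of $H^0(X,kL)$. For an invertible matrix $\sigma$ put $\psi_\sigma=\frac1k\log\sum|\sigma\cdot S_i|^2$. Define
\[
t_{k,m}:=\frac{n(n+1)-\bar S/k}{m}\in\Big[\frac1m,\frac{(n+1)^2}{m}\Big].
\]
The next lemma is essentially contained in \cite{P21,BHJ,DR}.

\begin{lemma}\label{pairs}
The function $\nu-\gamma_kJ$ is bounded below on $\BB_k$. The pair $\mathsf P_{k,m}$ is semistable if and only if $\gamma_k\geq t_{k,m}$. Moreover there are $b>0$ and a map $\sigma$ from a punctured disc to $G$, meromorphic at $0$, such that as $T\to\infty$
\[
J(\psi_{\sigma(e^{-T})})=bT+O(1),\qquad\nu(\psi_{\sigma(e^{-T})})=\gamma_kbT+O(1).
\]
\end{lemma}

\begin{proof}
Let $d=k^nV$. By \cite{P12} and \cite[\S\S3, 5]{P21} we have $\deg R=(n+1)d$ and $\deg\Delta=mt_{k,m}d$, and up to bounded functions on $G$
\begin{align*}
(n+1)d^2\,\nu(\psi_\sigma)&=\deg R\log\|\sigma\Delta\|^2-\deg\Delta\log\|\sigma R\|^2,\\
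k\deg R\;J(\psi_\sigma)&=\deg R\log\|\sigma\|^2-\log\|\sigma R\|^2.
\end{align*}
For $(v,w)=\mathsf P_{k,m}$ it follows that
\[
\log\|\sigma w\|^2-\log\|\sigma v\|^2=km(n+1)d^2\,(\nu-t_{k,m}J)(\psi_\sigma)+O(1).
\]
The left side is bounded below exactly when $(v,w)$ is semistable \cite[\S2]{P21}.

Choose a smooth compactification of $G$, with simple normal crossing boundary, on which $[\sigma]$, $[\sigma R]$ and $[\sigma\Delta]$ extend to morphisms. In terms of local equations $z_i$ of the boundary components,
\[
\nu=-\sum a_i\log|z_i|+O(1),\qquad J=-\sum b_i\log|z_i|+O(1).
\]
Here $b_i\geq0$. If $b_i=0$ then $a_i\geq0$, because $\nu\geq-AJ-C$. Hence $\gamma_k=\min_{b_i>0}a_i/b_i$, and $\nu-\gamma_kJ$ is bounded below. For $\sigma$ take a disc transverse to a minimizing component at a general point.
\end{proof}

\section{The Entropy of Bergman Metrics}

We use the following case of the Ohsawa--Takegoshi--Manivel theorem \cite[Theorem 4.1]{Dem}.\medskip

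\noindent$(*)$ \emph{Let $F_1,F_2$ be Hermitian line bundles on $X$. Suppose that the curvature of $F_1$ is a K\"ahler form $\eta$ and that of $F_2$ is at least $(n+1)\eta$. Let $\sigma$ be a section of $F_1^{\oplus n}$, transverse to zero, with $|\sigma|\leq e^{-1}$ and $\sigma(x)=0$. Then every $f\in(K_X\otimes F_2)_x$ extends to a global section of squared $L^2$ norm at most $C_n|f|^2/|\Lambda^nd\sigma(x)|^2$. All norms are taken with respect to $\eta$, and $C_n$ depends only on $n$.}\medskip

An \emph{embedding weight of degree $M$} is a function $\Theta=\log\sum|\sigma_i|^2_{h^M}$, where the sections $\sigma_i\in H^0(X,ML)$ embed $X$ in a projective space. Its \emph{form} is $\eta=M\om+dd^c\Theta$. Fix one such weight $\Theta_0$ of degree $r$, with form $\eta_0$.

\begin{lemma}\label{OT}
Let $\Theta$ be an embedding weight of degree $M$ with form $\eta$. Put $\ell=(n+1)M+r$. Let $k\geq\ell$, $u\in\HH$ and $\Phi=(k-\ell)u+(n+1)\Theta$. Then there is $\psi\in\BB_k$ such that
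\[
e^{k\psi-\Phi}dV\geq c_n\eta^n,\qquad\int e^{k\psi-\Phi}dV=h^0(X,kL),
\]
where $c_n>0$ depends only on $n$.
\end{lemma}

\begin{proof}
Define $\psi$ by an orthonormal basis for $\int|s|^2e^{-\Phi}dV$. The identity is then clear.

Fix $x\in X$. After a unitary change of the $\sigma_i$, we may assume that $\sigma_1,\dots,\sigma_n$ vanish at $x$ and have $\eta$-orthogonal differentials of standard length there. By Bertini's theorem, a small unitary perturbation among sections vanishing at $x$ makes $\sigma=e^{-1}(\sigma_1,\dots,\sigma_n)$ transverse to zero.

Take $F_1=ML$ with the metric $h^Me^{-\Theta}$, and $F_2=kL-K_X$ with the metric induced by $h^ke^{-\Phi}$ and $dV$. The curvature of $F_2$ is $(k-\ell)\om_u+(n+1)\eta+r\om-\theta\geq(n+1)\eta$. Now apply $(*)$ and the extremal property of the Bergman kernel.
\end{proof}

Put $r_1=(n+2)r$.

\begin{lemma}\label{demailly}
Let $j\geq r_1$ and $\vp,\chi\in\HH$. Suppose that $g=j\chi-(j-r_1)\vp$ satisfies $g\geq-C$ and $\int e^gdV\leq C$. Then
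\[
jI(\vp,\chi)\leq AH(\vp)+C.
\]
For every $\vp\in\HH$ there is such a $\chi$ in $\BB_j$.
\end{lemma}

\begin{proof}
Add constants so that $\sup\vp=0$ and $g$ is unchanged. By \eqref{gibbs},
\[
H(\vp)+C\geq\int g\,(\MA(\vp)-\MA(\chi))\geq jI(\vp,\chi)+r_1\int\vp\MA(\vp).
\]
Now use \eqref{IH}. The last assertion is Lemma \ref{OT} with $\Theta=\Theta_0$.
\end{proof}

\begin{proposition}\label{entropy}
For $\psi\in\BB_k$, $u\in\HH$ and $0<\delta<1$,
\[
(1-\delta)H(\psi)\leq H(u)+A\delta^{-1}kI(u,\psi)+C.
\]
\end{proposition}

\begin{proof}
Apply Lemma \ref{OT} to the embedding weight $k\psi+\Theta_0$ at the level $\ell=(n+1)k+r_1$. We obtain $\chi\in\BB_\ell$ such that $g=\ell(\chi-\psi)+r_1\psi$ satisfies
\[
\int e^gdV\leq C,\qquad Ce^gdV\geq(k\om_\psi+\eta_0)^n\geq C^{-1}(\MA(\psi)+dV).
\]
Thus $H(\psi)\leq\int g\MA(\psi)+C$, while $\int g\MA(u)\leq H(u)+C$ by \eqref{gibbs}. Also $\ell I(\psi,\chi)\leq AH(\psi)+C$ by Lemma \ref{demailly}.

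Put $D=kI(u,\psi)$. Apply \eqref{CS} to $\chi-\psi$ and to $\psi-0$, using the quasi-triangle inequality, \eqref{IH} and $\ell\leq Ak$. This gives
\[
H(\psi)-H(u)\leq\int g\,(\MA(\psi)-\MA(u))+C\leq A\sqrt{D\,(D+H(\psi)+C)}+C.
\]
The claim follows from Young's inequality.
\end{proof}

\begin{lemma}\label{osc}
For $\psi\in\BB_j$ we have $\osc\psi\leq Aj^nI(\psi)+C$.
\end{lemma}

\begin{proof}
Let $\sup\psi=0$, and let $x$ be a minimum point of $\psi$. We may assume that $s_i(x)=0$ for $i\geq1$. The functions $z_i=s_i/s_0$ identify $Y=\{|z|<1\}\subset X$ with a closed submanifold of the unit ball passing through $0$.

On $Y$ the function $g=-\log|s_0|^2$ is plurisubharmonic, $0\leq-j\psi\leq g\leq-j\psi+\log2$, and $dd^c|z|^2\leq4j\om_\psi$. Lelong's mean value inequality $g(x)\leq\int_Yg\,(dd^c|z|^2)^n$ gives $-\psi(x)\leq(4j)^nV\int(-\psi)\MA(\psi)+C$. The last integral is at most $I(\psi)+C$.
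\end{proof}

\section{Uniform Approximation by Bergman Metrics}

\begin{theorem}\label{approx}
For every $k\geq A$ and every $\vp\in\HH$ there is $\psi\in\BB_k$ with
\[
\nu(\psi)\leq\nu(\vp)+Ak^{-a}H(\vp)+C,\qquad|J(\psi)-J(\vp)|\leq Ak^{-a}H(\vp)+C.
\]
\end{theorem}

By Proposition \ref{entropy}, we need an approximation whose $I$-distance is much smaller than $H(\vp)/k$. Lemma \ref{demailly} just misses this. We shall gain by dominating a regularization of $\MA(\vp)$ by a Fubini--Study volume form of moderate degree. This requires polydiscs that avoid a hypersurface. Let $\mathbb D$ be the unit disc.

\begin{lemma}\label{cells}
Let $Z\subset\CC^n$ be an algebraic hypersurface of degree at most $d_0$, and put $d_1=d_0^{2^{n-1}}$. There is a set $\mathcal F$ of at most $nd_1$ nonzero polynomials of degree at most $d_1$ with the following property. For almost every $z\in\CC^n$ there are $f_1,\dots,f_n\in\mathcal F$ and an injective holomorphic map $\Psi:\mathbb D^n\to\CC^n\setminus Z$ such that $\Psi(0)=z$ and
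\[
\Big|\det\Big(\frac{\partial\log(f_i\circ\Psi)}{\partial w_j}(0)\Big)\Big|\geq c(n,d_0)>0.
\]
\end{lemma}

\begin{proof}
Let $Q_n$ be a squarefree equation of $Z$. Given $Q_j(z_1,\dots,z_j)$, change these $j$ variables linearly so that $Q_j$ is monic of degree $\deg Q_j$ in $z_j$. Let $Q_{j-1}$ be the squarefree part of its discriminant. Whenever some $Q_j$ is constant, replace it by $z_j$. Then $\deg Q_j\leq d_0^{2^{n-j}}$. Put
\[
\mathcal F=\{\partial_j^{\,l}Q_j:\ 1\leq j\leq n,\ 0\leq l<\deg Q_j\}.
\]
Fix a point $z$ at which no element of $\mathcal F$ vanishes. Let $\rho_j$ be the distance from $z_j$ to the roots of $Q_j(z_1,\dots,z_{j-1},\cdot)$.

We construct $\Psi_j(w_1,\dots,w_j)$ inductively, so that $(\Psi_1,\dots,\Psi_j)$ is injective and avoids $\{Q_j=0\}$. Each $\Psi_j$ will be an algebraic function of degree bounded in terms of $n,d_0$. Suppose this is done up to $j-1$, and write $w'=(w_1,\dots,w_{j-1})$. The roots $y_1(w'),y_2(w'),\dots$ of $Q_j(\Psi_1,\dots,\Psi_{j-1},\cdot)$ are holomorphic and distinct on $\mathbb D^{j-1}$. By elimination they are algebraic of bounded degree. Number them so that $|z_j-y_1(0)|=\rho_j$.

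For $i\neq1$ consider the zero-free function $g=y_i-y_1$ on a general line through $0$. Either it is constant, or it takes the value $g(0)$ at most $p=p(n,d_0)$ times. In both cases $\log(g/g(0))$ omits two of the values $2\pi\sqrt{-1}\,l$ with $1\leq l\leq p+2$. By Schottky's theorem and the Schwarz lemma, after shrinking $w'$ by a factor depending only on $n,d_0$ we have
\[
|g(w')-g(0)|\leq\tfrac18|g(0)|\leq\tfrac14|z_j-y_i(0)|.
\]
Set $\Psi_j=y_1(w')+(z_j-y_1(0))(1+w_j/4)$. For every $i$, the function $\Psi_j-y_i$ differs from $z_j-y_i(0)$ by at most $\frac12|z_j-y_i(0)|$, so it has no zero. This completes the induction, and $|\partial\Psi_j/\partial w_j(0)|\geq c\rho_j$ for all $j$.

Finally let $\lambda_j=\max_l|\partial_j^{\,l+1}Q_j/\partial_j^{\,l}Q_j|(z)$, and let $f_j=\partial_j^{\,l}Q_j$ realize the maximum. Taylor's formula at the nearest root gives $1\leq e^{\lambda_j\rho_j}-1$. So $\lambda_j\rho_j\geq\log2$. The matrix in the statement is triangular, and the lemma follows.
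\end{proof}

\begin{proof}[Proof of Theorem \ref{approx}]
Put $T=H(\vp)+1$ and $\beta=\lfloor k^{2^{-n-4}}\rfloor$. We may assume that $\beta$ exceeds any given constant $A$.

\emph{Step 1: regularization.} By Lemma \ref{demailly} there is $\phi\in\BB_{\beta^2}$ with $I(\vp,\phi)\leq AT/\beta^2+C$. Normalize it by $\sup\phi=0$. By the Aubin--Yau theorem there is $u\in\HH$ with
\begin{equation}\label{AY}
\mu:=\MA(u)=e^{\beta(u-\phi)}dV.
\end{equation}
By \eqref{gibbs}, $\beta\int(u-\phi)\MA(\vp)\leq H(\vp)$. Hence, by \eqref{CS},
\begin{align*}
H(u)-H(\vp)&\leq-\beta I(u,\phi)+\beta\int(u-\phi)(\MA(\phi)-\MA(\vp))\\
&\leq-\tfrac\beta2I(u,\phi)+A\beta I(\vp,\phi).
\end{align*}
Since $H(u)\geq0$, we conclude that
\begin{equation}\label{step1}
H(u)\leq H(\vp)+AT/\beta+C,\qquad I(u,\vp)\leq AT/\beta+C.
\end{equation}
The maximum principle gives $u\leq C$. By \eqref{IH}, $I(\phi)\leq AT+C$. So Lemma \ref{osc} gives a constant $A_1$ of type $A$ with
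\begin{equation}\label{density}
\log(\mu/dV)\leq\beta\osc\phi+C\leq A_1\beta^{2n+1}T+C.
\end{equation}

\emph{Step 2: domination by logarithmic forms.} Write $e^{\beta^2\phi}=\sum|s_i|^2$. Let $s=\sum c_is_i$ with $c$ a unit vector, and let $s'$ be a unit vector of $H^0(X,2rL)$ for a fixed Hermitian norm. The measure
\[
\mu'=e^{\beta u}|s|^{-2/\beta}|s'|^{-1}dV
\]
satisfies $\mu\leq C\mu'$. Its average over the two unit spheres is at most $C\mu$, because $1/\beta<1$. So we may choose $s,s'$ with $\mu'(X)\leq C$. Off $\{ss'=0\}$ the local densities of $\mu'$ are plurisubharmonic, since $dd^c$ of their logarithm is $\beta\om_u+r\om+\theta>0$.

Fix, independently of $\vp$, a finite map $\pi=[Z_0:\dots:Z_n]:X\to\PP^n$ given by sections of $rL$. The image of $\{ss'=0\}$ and the branch locus form a hypersurface of degree at most $d_0\leq A\beta^2$. Apply Lemma \ref{cells} to it in the chart $Z_0\neq0$; here $d_1\leq A\beta^{2^n}$. For almost every $x\in X$, the polydisc centred at $\pi(x)$ lifts to an embedded polydisc in $X\setminus\{ss'=0\}$ centred at $x$. By the mean value inequality, the density of $\mu'$ at its centre is at most $C$. Therefore, for some $f_j\in\mathcal F$ depending on $x$,
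\begin{equation}\label{dom}
\mu\leq C\bigwedge_{j=1}^n\pi^*\big(i\,\partial\log f_j\wedge\overline{\partial\log f_j}\big)\qquad\text{at }x.
\end{equation}

\emph{Step 3: domination by a Fubini--Study form.} Write each $f\in\mathcal F$ as $Q/Z_0^{d_1}$ with $Q$ homogeneous of degree $d_1$. Let $\mathcal Q$ consist of these polynomials $Q$ and of $Z_0^{d_1}$. Scale each of them so that the function $\chi_Q=\log(|Q|^2/|Z|^{2d_1})$ on $X$ has supremum $0$. Each $\pi^*\partial\log f$ is a difference of two of the forms $\partial\chi_Q$. Put
\[
\tau=T/\beta^2,\qquad\Lambda=\lceil A_1rd_1\beta^{2n+3}/\alpha\rceil,
\]
\[
\Theta=\Theta_0+\sum_{Q\in\mathcal Q}\sum_{l=0}^{\Lambda}\log\big(|Q|_h^2+e^{-l\tau}|Z|_h^{2d_1}\big).
\]
This is an embedding weight, and its form satisfies $\eta\geq\eta_0$. Its degree is $M=r+|\mathcal Q|(\Lambda+1)rd_1$, and $\osc\Theta\leq|\mathcal Q|(\Lambda+1)\Lambda\tau+C$. With $b=3\cdot2^n+4n+4$ we get
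\begin{equation}\label{size}
M\leq A\beta^b,\qquad\osc\Theta\leq A\beta^bT+C.
\end{equation}

The term of $\Theta$ indexed by $(Q,l)$ contributes to $\eta$ at least
\[
\frac{e^{\chi_Q+l\tau}}{(1+e^{\chi_Q+l\tau})^2}\,d\chi_Q\wedge d^c\chi_Q\geq\frac14e^{-|\chi_Q+l\tau|}\,d\chi_Q\wedge d^c\chi_Q.
\]
Let $y=\sum_Q(-\chi_Q-\Lambda\tau)_+$. At each point, and for each $Q$, some $l$ satisfies $|\chi_Q+l\tau|\leq\tau+y$. So \eqref{dom} gives $\mu\leq Ce^{n(\tau+y)}\eta^n$ almost everywhere. By \eqref{skoda}, $\int e^{-\alpha\chi_Q/(rd_1)}dV\leq C$. Together with \eqref{density} this gives
\[
\int y\,d\mu\leq C\exp\Big(A_1\beta^{2n+1}T-\frac{\alpha\Lambda\tau}{rd_1}\Big)\leq C.
\]
Hence
\begin{equation}\label{small}
\Ent(\mu|\eta^n)\leq nT/\beta^2+C.
\end{equation}

\emph{Step 4: the approximation.} Let $\ell=(n+1)M+r\leq A\beta^b$. Since $2b+2\leq2^{n+4}$, we have $k\geq\beta^{2b+2}$. So $k/\ell$ exceeds any given constant $A$. Let $\psi\in\BB_k$ be given by Lemma \ref{OT} for $\Theta$ and $u$. Define $\xi$ by
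\[
\ell\xi=(n+1)\Theta+\log(\eta^n/dV).
\]
The Gauss equation gives $\Ric(\eta)\leq(n+1)\eta$. So $\ell\om_\xi=(n+1)\eta-\Ric(\eta)+r\om-\theta$ is positive, and $\xi\in\HH$. We have $\ell\xi\geq(n+1)\Theta-C$ because $\eta\geq\eta_0$. By Jensen's inequality, $\ell\sup\xi\leq\ell\int\xi\,dV+C\leq(n+1)\sup\Theta+C$. Since $I(\xi)\leq\osc\xi$, it follows from \eqref{IH}, \eqref{step1} and \eqref{size} that
\begin{equation}\label{xi}
\ell^2I(u,\xi)\leq A\beta^{2b}T+C.
\end{equation}

Now consider
\[
g=\log\frac{e^{k\psi-\Phi}dV}{\eta^n}=k(\psi-u)+\ell(u-\xi).
\]
Lemma \ref{OT} gives $g\geq-C$ and $\int e^g\eta^n\leq C$. By \eqref{gibbs} and \eqref{small}, $\int g\,d\mu\leq nT/\beta^2+C$. Write $I_0=I(u,\psi)$. Then, by \eqref{CS},
\[
nT/\beta^2+C\geq\int g\,(\MA(u)-\MA(\psi))\geq kI_0-A\ell\sqrt{I_0\,(I_0+I(u,\xi))}.
\]
Since $k/\ell$ is large, Young's inequality and \eqref{xi} give
\[
kI_0\leq AT/\beta^2+A\ell^2I(u,\xi)/k+C\leq AT/\beta^2+C.
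\]
Apply Proposition \ref{entropy} with $\delta=1/\beta$, and then \eqref{step1}. We obtain
\[
H(\psi)\leq H(\vp)+AT/\beta+C,\qquad I(\vp,\psi)\leq AT/\beta+C.
\]
The theorem follows from \eqref{holder} and \eqref{IH}, because $\beta^{-\kappa}\leq Ak^{-a}$.
\end{proof}

\section{Stability of One Embedding and Properness of the Mabuchi Energy}

\begin{proof}[Proof of Theorem \ref{rate}]
Clearly $-A\leq\gamma\leq\gamma_k$. For $\psi\in\BB_r$ with $\sup\psi=0$, the defining sections are bounded in $C^1$. Thus $\om_\psi\leq Ce^{r\osc\psi}\om$. By Lemma \ref{osc},
\[
H(\psi)\leq nr\osc\psi+C\leq AJ(\psi)+C.
\]
The oscillation, and hence $J$, is unbounded on $\BB_r$. So $\gamma\leq\gamma_r\leq A$.

Let $t<\gamma_k$ with $|t|\leq|\gamma|+1$. By Theorem \ref{approx}, with $\eps=Ak^{-a}$, we have on all of $\HH$
\[
\nu-tJ\geq-\eps H-C\geq-\eps(\nu+AJ)-C.
\]
Hence $\gamma\geq(t-A\eps)/(1+\eps)\geq t-Ak^{-a}$. For $k\geq A$ the value $t=\gamma+1$ is therefore excluded, so $\gamma_k\leq\gamma+1$. Now let $t$ increase to $\gamma_k$.
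\end{proof}

The next proposition contains Corollary \ref{open}.

\begin{proposition}\label{gap}
Consider a smooth projective family of polarized manifolds over a reduced complex scheme $S$ of finite type. Then $U=\{\gamma>0\}\subset S$ is Zariski open, and $\inf_U\gamma>0$.
\end{proposition}

\begin{proof}
We may assume that the Hilbert polynomial is constant. By \cite{CC,BDL20}, $U$ is the locus of cscK fibres with finite automorphism group. It is open in the Euclidean topology by the implicit function theorem \cite{FS}.

For each $m$ choose $k(m)$ so that the error in Theorem \ref{rate} is at most $1/2m$. Let $S_m$ be the locus where $\mathsf P_{k(m),m}$ is semistable. By Lemma \ref{pairs},
\[
\{\gamma\geq(n+1)^2/m\}\subset S_m\subset\{\gamma\geq1/2m\}.
\]
In particular $U=\bigcup S_m$. After stratifying $S$, the resultant and the hyperdiscriminant depend algebraically on the fibre. Semistability of pairs is a constructible condition \cite{Der}. So each $S_m$ is constructible.

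We prove by Noetherian induction that $\inf_{U\cap Z}\gamma>0$ for every closed $Z\subset S$. We may assume that $Z$ is irreducible and meets $U$. Then $U\cap Z$ is a nonempty Euclidean open subset of $Z$. By Baire's theorem some $S_m\cap Z$ is Zariski dense in $Z$, and hence contains a nonempty Zariski open subset. On this subset $\gamma\geq1/2m$, and the induction hypothesis applies to its complement.

It follows that $U=S_m$ for large $m$. A constructible set which is open in the Euclidean topology is Zariski open.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose that $\mathsf P_{k,m}$ is semistable. Then $\gamma_k\geq1/m$, and so $\gamma\geq1/m-Ak^{-a}$. This is positive as soon as $k>(Am)^{1/a}$.

Conversely, the manifolds $(X,rL)$ under consideration are fibres of one family over an open subset of a Hilbert scheme, and $\gamma(X,L)=r\gamma(X,rL)$. By Proposition \ref{gap} there is $\eps_0=\eps_0(P)>0$ such that $\gamma>0$ implies $\gamma\geq\eps_0$. If $\nu$ is proper and $m\geq m_0:=(n+1)^2/\eps_0$, then $\gamma_k\geq\gamma\geq t_{k,m}$. So $\mathsf P_{k,m}$ is semistable.
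\end{proof}

\section{A Stable Manifold without cscK Metrics}

In this section we prove Theorem \ref{example}.

\subsection{The manifold}
Let $(a_1,a_2,a_3)=(1001/1000,2,3)$ and $\lambda=1/\sqrt2$. For a rational $t\in(0,1)$ put
\[
p(x)=\prod_{i=1}^3(a_i^2-x^2),\qquad F(x)=2p(1)(1-x^2)(x^2-\tfrac12)^2(1-t+tx^2).
\]
Then $F(\pm1)=0$ and $F'(\pm1)=\mp p(1)$. Inside $(-1,1)$ the polynomial $F$ is positive, apart from double zeros at $\pm\lambda$. Partial fractions give rational numbers $e_i$ and $\bar S$ with
\begin{equation}\label{pf}
\frac{F''}{p}=\sum_i\frac{2a_ie_i}{a_i^2-x^2}-\bar S,\qquad2a_ie_i=\frac{F''(a_i)}{\prod_{j\neq i}(a_j^2-a_i^2)}.
\end{equation}
We compute
\[
\frac{F''}{2p(1)}=(1-t)(-30x^4+24x^2-\tfrac52)+t(-56x^6+60x^4-15x^2+\tfrac12),
\]
which is negative for $x\geq1$. Hence $e_1,e_3<0<e_2$. The number $e_2$ is an affine function of $t$ with rational coefficients. It equals $0.61\ldots$ at $t=0$ and $4.29\ldots$ at $t=1$. Fix $t$ so that $e_2=1$.

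Choose curves $C_1',C_3$ of genus at least $2$, with line bundles $N_1',N_3$ satisfying
\[
\chi(C_1')=e_1\deg N_1',\qquad\chi(C_3)=e_3\deg N_3,
\]
where $\chi$ is the topological Euler characteristic. Let $C_1\to C_1'$ be a connected \'etale cover with group $K=(\mathbb Z/2)^3$, and let $N_1$ be the pullback of $N_1'$. Let $K$ act trivially on $C_3$, and on $C_2=\PP^1$ through a surjection onto the Klein four group in $PGL_2$. Put
\[
Y=C_1\times C_2\times C_3,\qquad N=N_1\boxtimes\mathcal O(2)\boxtimes N_3.
\]
The bundle $N$ is $K$-linearized. It has an invariant metric with curvature $\om_1+\om_2+\om_3$, where $\om_i$ is a K\"ahler form on $C_i$ with $\Ric(\om_i)=e_i\om_i$.

Let $\tilde X\to Y\times Y$ be the bundle of lines in $\mathrm{pr}_1^*N\oplus\mathrm{pr}_2^*N$, with its two distinguished sections $D_\pm$. Fix $\tau\in K\setminus\{1\}$. Let $\Gamma$ be generated by the diagonal action of $K$ and by
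\[
\iota(y_1,y_2,[v_1:v_2])=(y_2,\tau y_1,[v_2:\tau v_1]).
\]
Every element of $\Gamma\setminus K$ has square $\tau$, so $\Gamma$ acts freely. We define $X=\tilde X/\Gamma$.

We record two facts.
\begin{enumerate}
\item[(a)] $Y\times Y$ has no nonzero $K$-invariant holomorphic vector field.
\item[(b)] Holomorphic functions on $U_0=\tilde X\setminus(D_+\cup D_-)$ are constant. Indeed, their Laurent coefficients are sections of the bundles $N^j\boxtimes N^{-j}$.
\end{enumerate}
So a $K$-invariant holomorphic vector field on $\tilde X$ is a multiple of the Euler field of the fibres. Since $\iota$ reverses this field, $X$ has no holomorphic vector fields, and $\Aut(X,L)$ is finite for every polarization $L$.

\subsection{Almost cscK metrics}
We recall the Calabi ansatz; see \cite{ACGT} or \cite[\S2.6]{TZ}. Let $\om_i^\pm$ be the pullbacks of $\om_i$ from the two factors $Y$, and let $s=\log(|v_2|^2/|v_1|^2)$. For $\eps>0$ put $F_\eps=F+\eps q$, where $q=(1-x^2)^2$. Define $x=x_\eps(s)\in(-1,1)$ by $dx/ds=F_\eps/p$ and $x(0)=0$. Then
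\[
\om_\eps=\sum_i\big((a_i+x)\om_i^++(a_i-x)\om_i^-\big)+dx\wedge d^cs
\]
extends to a $\Gamma$-invariant K\"ahler form on $\tilde X$, in a rational class independent of $\eps$. A multiple of this class descends to a polarization $L$ of $X$. We suppress the multiple, and write $\om_\eps=\om+dd^c\vp_\eps$ with $\om$ and $\vp_\eps$ invariant. Pullback to $\tilde X$ preserves the functionals $\nu$, $J$ and $E$.

The law of $x$ under $\MA(\vp_\eps)$ is $p\,dx/\int_{-1}^1p$. The Ricci form is
\[
\sum_ie_i(\om_i^++\om_i^-)-(F_\eps'/p)\,dd^cs-(F_\eps'/p)'\,dx\wedge d^cs.
\]
So the Ricci curvature is bounded uniformly for $\eps\leq1$. By \eqref{pf}, the scalar curvature is $\bar S-\eps q''/p$.

The Legendre transform of the fibre potential has second derivative $p/F_\eps$. Two integrations by parts in the first variation of $\nu$ therefore give
\[
\frac{d}{d\eps}\nu(\vp_\eps)=\eps\int_{-1}^1\frac{pq^2}{F_\eps^2}\,dx\Big/\int_{-1}^1p\,dx>0.
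\]
Thus $\nu(\vp_\eps)$ is bounded above as $\eps\to0$. The sets $\{|x_\eps|>\lambda\}$ have fixed positive mass and shrink to $D_+\cup D_-$. Hence $H(\vp_\eps)\to\infty$, and so $J(\vp_\eps)\to\infty$. This proves that $\gamma\leq0$.

Let $U_\pm=U_0\cup D_\pm$, where $x=\pm1$ on $D_\pm$. The same ansatz with $F$ in place of $F_\eps$ defines complete cscK metrics on $U_0,U_+,U_-$, with $x$ ranging over $(-\lambda,\lambda)$, $(\lambda,1]$ and $[-1,-\lambda)$ respectively. As $\eps\to0$, $\om_\eps$ converges locally smoothly to the first of these. After pulling back by suitable real fibre scalings, it converges to the other two. The scalings commute with $K$ and may be chosen to be exchanged by $\iota$. The three limits together carry the whole volume. Since $p$ is even with rational coefficients, the proportion carried by $U_0$ is
\begin{equation}\label{irr}
\int_{-\lambda}^\lambda p\Big/\int_{-1}^1p\ \in\ \lambda\,\mathbb Q_{>0},\quad\text{which is irrational.}
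\end{equation}

Let $\mathcal D=\bar\partial\nabla^{1,0}$, so that $\mathcal D^*\mathcal D$ is the Lichnerowicz operator.

\begin{lemma}\label{liouville}
On each of the three limits, a bounded real $K$-invariant weak solution of $\mathcal D^*\mathcal Df=0$ is an affine function of $x$.
\end{lemma}

\begin{proof}
The zeros of $F$ at $\pm\lambda$ are double. So along each end $dx/ds\asymp s^{-2}$ and $d^jx/ds^j=O(|s|^{-j-1})$ for $j\geq1$. Near $s=s_0$ write the fibre coordinate as $\exp(s_0(\frac12+w))$. This gives \'etale charts of fixed size in which the metric is uniformly Euclidean, with uniformly bounded derivatives. By interior elliptic estimates, $f$ is smooth and all its covariant derivatives are bounded.

Integrate $f\,\mathcal D^*\mathcal Df$ by parts against cutoffs $\chi(s/j)$. Their derivatives are bounded and supported on sets whose volume tends to $0$ as $j\to\infty$. Hence $\mathcal Df=0$.

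Thus $\nabla^{1,0}f$ is a bounded holomorphic vector field. Its projection to $Y\times Y$ is constant along the fibres by Liouville's theorem, and so it vanishes by (a). By (b), $\nabla^{1,0}f$ is a constant multiple $c\nabla^{1,0}x$ of the Euler field. Then $f-cx$ is holomorphic, hence constant.
\end{proof}

\subsection{The rays of an arc}
Suppose, for a contradiction, that $\gamma_k\leq0$ for some $k\geq r$. Take the arc of Lemma \ref{pairs}, and multiply it by a power of the parameter so that it is holomorphic with $\sigma(0)\neq0$. Let $\psi_T$ be the pullback of $\psi_{\sigma(e^{-T})}$ to $\tilde X$, and let $\psi_\infty$ be the pullback of $\frac1k\log\sum|\sigma(0)\cdot S_i|^2$. From now on $\HH$ refers to $\tilde X$. We have $\psi_T\to\psi_\infty$ pointwise, and for large $T$
\begin{equation}\label{arc}
\begin{gathered}
\nu(\psi_T)\leq C,\qquad E(\psi_T)=-bT+O(1)\ \text{ with }b>0,\\
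-C_1T\leq\psi_T\leq\max(\psi_\infty,-2T/k)+C.
\end{gathered}
\end{equation}

For $\vp\in\HH$ let $(u_t^{\vp,T})_{0\leq t\leq T}$ be the weak geodesic from $\vp$ to $\psi_T$. Along it $E$ is affine and $\nu$ is convex \cite{BB}. For fixed $t$ the potentials $u_t^{\vp,T}$ are therefore bounded and have bounded entropy. So they are precompact for the distance $d_1$ \cite{BBEGZ,BDL17}.

Let $T\to\infty$ along a fixed ultrafilter. Geodesics depend continuously on their endpoints, and $\nu$ is lower semicontinuous \cite{BDL17}. We obtain a geodesic ray $u_t^\vp$ from $\vp$, convex and nonincreasing in $t$, with
\begin{equation}\label{ray}
\begin{gathered}
\nu(u_t^\vp)\leq\nu(\vp),\qquad E(u_t^\vp)=E(\vp)-bt,\\
-C_1t\leq u_t^\vp-\vp\leq0,\qquad\|u_t^\vp-u_t^{\vp'}\|_\infty\leq\|\vp-\vp'\|_\infty.
\end{gathered}
\end{equation}
The second line follows from the comparison principle. Let $f^\vp\in[-C_1,0]$ be the initial velocity of the ray. It is $\Gamma$-invariant when $\vp$ is.

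\begin{lemma}\label{atoms}
The law of $f^\vp$ under $\MA(\vp)$ is independent of $\vp$. Its only possible atom is at $0$, and the mass of that atom is rational.
\end{lemma}

\begin{proof}
We first show that $u_\infty:=\inf_tu_t^\vp$ equals $\psi_\infty+O(1)$. In this proof $C$ may depend on $\vp$. Comparison with the constant path $\psi_T-C$ gives $u_\infty\geq\psi_\infty-C$.

For the reverse inequality, pass to a log resolution of $\psi_\infty$. Cover it by finitely many unit polydiscs on which $\psi_\infty=\frac2k\sum m_i\log|z_i|+O(1)$ and the pullback of $\om$ has a bounded potential $g$. The function
\[
M(\rho,t)=\sup\{g+u_t^{\vp,T}:|z_i|<e^{\rho_i}\},\qquad\rho_i\leq0,
\]
is convex. Take $t=-\sum m_i\rho_i>0$. Then $M(0,0)\leq C$, and $M(T\rho/t,T)\leq C-2T/k$ by \eqref{arc}. Hence $M(\rho,t)\leq C-2t/k$. Letting $T\to\infty$ gives $u_\infty\leq\psi_\infty+C$.

Following \cite{RWN}, for $c\leq0$ consider the $\om$-psh function $\hat u_c=\inf_t(u_t^\vp-ct)$. It equals $\vp$ exactly on $\{f^\vp\geq c\}$. If $w$ is $\om$-psh and $w\leq\min(\vp,\hat u_c+C)$, then comparison on $[0,T]$ gives $u_t^\vp\geq w+ct-Ct/T$. Thus $w\leq\hat u_c$. So $\hat u_c$ is the envelope of its own singularity type below $\vp$.

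By \cite{DT}, the non-pluripolar Monge--Amp\`ere measure of such an envelope is the restriction of $\MA(\vp)$ to the contact set. Therefore
\[
\mathfrak m(c):=\MA(\vp)\{f^\vp\geq c\}=\int\MA(\hat u_c).
\]
Total non-pluripolar mass is monotone with respect to singularity type \cite{WN}. By \eqref{ray}, $\mathfrak m$ is thus independent of $\vp$. Also $\mathfrak m(0)$ is the mass of $\psi_\infty$. This is the normalized self-intersection of the moving part of a linear system, so it is rational.

Finally, $\hat u_{(1-\delta)c}\geq(1-\delta)\hat u_c+\delta\hat u_0$ gives $\mathfrak m((1-\delta)c)\geq(1-\delta)^7\mathfrak m(c)$ for $0<\delta<1$. So there is no atom at any $c<0$.
\end{proof}

\begin{lemma}\label{velocity}
Let $S_\vp$ be the scalar curvature of $\om_\vp$, and put $w_t=u_t^\vp-\vp$. Then
\[
\int f^\vp\MA(\vp)=-b,\qquad\int f^\vp(\bar S-S_\vp)\MA(\vp)\leq0,
\]
\[
\int|w_t/t-f^\vp|\MA(\vp)\leq C_2\sqrt t.
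\]
Here $C_2$ depends only on $C_1$ and on a bound for the Ricci curvature of $\om_\vp$.
\end{lemma}

\begin{proof}
Write the Chen--Tian formula with $\om_\vp$ as reference metric. In its energy terms replace $\om_{u_t^\vp}$ by $\om_\vp$. After integration by parts, the error is at most $C_2I_t$, where $I_t=I(u_t^\vp,\vp)$. So \eqref{ray} gives
\begin{equation}\label{expand}
\Ent(\MA(u_t^\vp)|\MA(\vp))+\int w_t(\bar S-S_\vp)\MA(\vp)\leq C_2I_t.
\end{equation}
Now $I_t\leq C_1t\,\|\MA(u_t^\vp)-\MA(\vp)\|$, where the norm is the total variation. So the entropy in \eqref{expand} is $O(t)$. By Pinsker's inequality the total variation is $O(\sqrt t)$, and hence $I_t=O(t^{3/2})$.

Divide \eqref{expand} by $t$ and let $t\to0$ to get the second assertion. Concavity of $E$ gives $-bt\leq\int w_t\MA(\vp)\leq-bt+I_t$. Since $w_t/t$ decreases to $f^\vp$ as $t\to0$, the other two assertions follow.
\end{proof}

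\subsection{Proof of Theorem \ref{example}}
Put $f_\eps=f^{\vp_\eps}$. Lemma \ref{velocity} applies to $\vp_\eps$ with $C_2$ independent of $\eps$. For fixed $t$, the corresponding functions $w_t$ are uniformly bounded and $\om_\eps$-psh. So they are precompact in $L^1_{\rm loc}$ on each of the three limits. By Lemma \ref{velocity} the same is true of the $f_\eps$. Pass to a subsequence converging to a function $f$ on $U_0\sqcup U_+\sqcup U_-$. It is bounded and $\Gamma$-invariant. No volume is lost in the limit, so the law of $f$ is the one in Lemma \ref{atoms}.

Let $\zeta$ be a real test function on one of the limits, transported to $\tilde X$ by the fibre scalings. Put $\vp=\vp_\eps+\delta\zeta$. For small $\eps$ and $|\delta|$, these metrics have uniformly bounded Ricci curvature and are uniformly equivalent to $\om_\eps$. Lemma \ref{velocity} and \eqref{ray}, with $t=|\delta|^{2/3}$, give
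\[
\int|f^\vp-f_\eps|\MA(\vp_\eps)\leq C\big(\sqrt t+|\delta|/t\big)\leq C|\delta|^{1/3}.
\]
With a suitable normalization of the Lichnerowicz operator, we have
\[
\bar S-S_\vp=\delta\,\mathcal D^*\mathcal D\zeta+O(\delta^2)+o(1)
\]
uniformly on $\tilde X$ as $\eps\to0$. The second assertion of Lemma \ref{velocity} therefore yields, in the limit,
\[
\delta\int f\,\mathcal D^*\mathcal D\zeta\leq C|\delta|^{4/3}.
\]
Both signs of $\delta$ are allowed, so $\mathcal D^*\mathcal Df=0$ weakly.

By Lemma \ref{liouville}, $f$ is affine in $x$ on each limit. Since $\iota^*x=-x$, it is constant on $U_0$ and has the same law on $U_+$ as on $U_-$. So there are two cases. Either the law of $f$ has an atom of the irrational mass \eqref{irr}, or $f$ is everywhere equal to its mean $-b<0$. Both contradict Lemma \ref{atoms}.

Thus $\gamma_k>0$ for every $k\geq r$. Theorem \ref{rate} gives $\gamma\geq0$, and so $\gamma=0$. Since $\Aut(X,L)$ is finite, there is no cscK metric in $c_1(L)$ by \cite{BDL20}.

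Finally, a nontrivial normal ample test configuration induces a ray in $\BB_k$ for some large $k$. By \cite{BHJ}, the slope of $J$ along this ray is positive, and the slope of $\nu$ is at most the Donaldson--Futaki invariant. Since $\gamma_k>0$, that invariant is positive. Hence $(X,L)$ is K-stable.\qed

\end{document}
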